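\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\wti}{\widetilde}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\hiso}{h_{\mathrm{iso}}}
\newcommand{\hvol}{h_{\mathrm{vol}}}
\newcommand{\hBr}{h_{\mathrm{Br}}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

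\title[Rigidity in Cheeger's inequality]{Rigidity in Cheeger's Inequality
for Universal Covers and the \(p\)-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let \((M,g)\) be a closed Riemannian manifold.  Suppose either that \(g\) is
nonpositively curved, or that \(M\) is aspherical with word-hyperbolic
fundamental group and \(g\) is arbitrary.  We prove that Cheeger's inequality
\(\hiso^2\leq4\lambda_1\) is an equality on the universal cover exactly when
\(g\) is locally symmetric.  More generally, the function
\[
  p\longmapsto p\,\lambda_{1,p}(\wti M)^{1/p},\qquad 1\leq p<\infty,
\]
is constant for locally symmetric metrics and strictly increasing for all
others.  We also show that \(4\lambda_1(\wti M)\) equals the entropy of
Brownian motion only for locally symmetric metrics, which answers a question
of Ledrappier.  The proof extracts from a ground state a distance function
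with constant Laplacian, and a recurrence argument turns that function into a
Busemann function.
\end{abstract}
\maketitle

\section{Introduction}

Let \(X\) be a complete noncompact Riemannian manifold.  Its bottom spectrum
and its Cheeger constant are
\[
  \lambda_1(X)=\inf_{0\neq u\in C_c^\infty(X)}
  \frac{\int_X|\nabla u|^2\,dV}{\int_Xu^2\,dV},
  \qquad
  \hiso(X)=\inf_{\Omega\Subset X}
  \frac{\area(\partial\Omega)}{\vol(\Omega)}.
\]
Cheeger \cite{Che70} proved that
\begin{equation}\label{eq:cheeger}
  \hiso(X)^2\leq4\lambda_1(X).
\end{equation}
Every symmetric space of nonpositive curvature attains equality (see
\cite{PS04} and \cite{Wan13}).  So do many other manifolds, including
nonsymmetric homogeneous spaces of negative curvature; examples are given in
Subsection~\ref{subsec:role}.

\medskip
We settle the equality case for the universal covers of two classes of closed
manifolds.

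\begin{theorem}\label{thm:main}
Let \((M^m,g)\), \(m\geq2\), be a closed connected Riemannian manifold
satisfying one of the following conditions.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item \(\sec_g\leq0\).
\item \(M\) is aspherical and \(\pi_1(M)\) is word-hyperbolic.
\end{enumerate}
Then
\[
  \hiso(\wti M)^2=4\lambda_1(\wti M)
\]
if and only if \((M,g)\) is locally symmetric.
\end{theorem}

Condition (A) allows every rank.  Condition (B) is purely topological.  Thus
on a closed hyperbolic manifold, \eqref{eq:cheeger} is strict for the lift of
every Riemannian metric of nonconstant curvature.  If a closed manifold admits
a negatively curved metric but no locally symmetric one, it is strict for
every metric.

\medskip
Cheeger's inequality compares two members of a continuous family.  For
\(1\leq p<\infty\), put
\[
  \lambda_{1,p}(X)=\inf_{0\neq u\in C_c^\infty(X)}
  \frac{\int_X|\nabla u|^p\,dV}{\int_X|u|^p\,dV},
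  \qquad
  \Lambda_p(X)=p\,\lambda_{1,p}(X)^{1/p}.
\]
Then \(\Lambda_1=\hiso\) and \(\Lambda_2=2\sqrt{\lambda_1}\).  H\"older's
inequality shows that \(\Lambda_p\) is nondecreasing in \(p\) (compare
\cite{Lin93}).

\begin{theorem}\label{thm:p}
Let \((M,g)\) satisfy \textup{(A)} or \textup{(B)}.  If \((M,g)\) is locally
symmetric, then \(p\mapsto\Lambda_p(\wti M)\) is constant on \([1,\infty)\).
Otherwise it is strictly increasing.
\end{theorem}

There is also a probabilistic upper bound for \(4\lambda_1\).  Let \(p_t\) be
the fundamental solution of \(\partial_t=\Delta\) on \(\wti M\) with pole at a
point \(o\).  Kaimanovich's entropy of Brownian motion \cite{Kai86} is
\[
  \hBr(\wti M)=\lim_{t\to\infty}-\frac1t\int_{\wti M}p_t\log p_t\,dV .
\]
Ledrappier proved that \(4\lambda_1\leq\hBr\) \cite{Led90}.  In
\cite[Section~1]{Led11} he left open whether, in negative or nonpositive
curvature, equality forces local symmetry.  It does.

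\begin{theorem}\label{thm:entropy}
Let \((M,g)\) satisfy \textup{(A)} or \textup{(B)}.  Then
\(4\lambda_1(\wti M)=\hBr(\wti M)\) if and only if \((M,g)\) is locally
symmetric.
\end{theorem}

We know of no earlier proof of these three statements, even for strictly
negative curvature.  The main text treats \(p=2\), and Theorem~\ref{thm:p} is
proved in Appendix~\ref{app:p}.

\subsection*{Related rigidity results under curvature bounds}

If \(\sec_g\leq-1\), then \(2\sqrt{\lambda_1(\wti M)}\geq m-1\) by McKean
\cite{McK70}, and \(\hiso(\wti M)\geq m-1\) by Yau \cite{Yau75}.  Jin and Zhu
\cite{JZ26} proved that \(\Lambda_p(\wti M)=m-1\) for one \(p>1\) forces
\(\wti M\cong\bH^m(-1)\).  Their hypothesis gives \(\Lambda_1=\Lambda_p\), and
\(\bH^m(-1)\) is the only symmetric space with \(\sec\leq-1\) and
\(\Lambda_p=m-1\).  Their theorem is therefore a special case of
Theorem~\ref{thm:p}.  Jin, X.~Wang and Zhu \cite{JWZ26} obtained the same
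conclusion from \(\hiso(\wti M)=m-1\); that result is not a consequence of
ours.  Under the bound \(\operatorname{Ric}_g\geq-(m-1)g\), X.~Wang
\cite{Wan08} showed that \(4\lambda_1(\wti M)=(m-1)^2\) again characterizes
hyperbolic space.

In each of these theorems a curvature bound prescribes the extremal value, and
equality in a comparison theorem identifies the metric.  Here no value is
prescribed, and the extremals include every symmetric space of noncompact
type.  In a different direction, De~Ponti, Mondino and Semola \cite{DMS21}
proved that Cheeger's inequality is always strict on
\(\mathrm{RCD}(K,\infty)\) spaces of finite diameter.

\subsection*{The chain from isoperimetry to entropy}

Let \(\ell\) be the linear drift of Brownian motion on \(\wti M\), and let
\(\hvol\) be the volume entropy.  For every closed manifold with infinite
fundamental group,
\begin{equation}\label{eq:chain}
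  \hiso^2\leq4\lambda_1\leq\hBr\leq\ell\,\hvol\leq\hvol^2
\end{equation}
(see \cite{Led10} and \cite[Section~1]{Led11}).  Earlier characterizations of
symmetric spaces by this chain use its right end.  We rely on the following
two.

\begin{theorem}[Ledrappier {\cite[Theorem~1.1]{Led11}}]\label{thm:led}
A closed manifold of nonpositive curvature with
\(4\lambda_1(\wti M)=\hvol(\wti M)^2\) is locally symmetric.
\end{theorem}

\begin{theorem}[Zimmer \cite{Zim12}]\label{thm:zim}
Let \(M\) be a closed manifold without conjugate points.  Suppose that the
Busemann functions of all geodesic rays in \(\wti M\) are \(C^2\) and have the
same constant Laplacian.  If \(\wti M\) is Gromov hyperbolic, then \(M\) is
locally symmetric.
\end{theorem}

Both rest on the work of Foulon--Labourie \cite{FL92},
Benoist--Foulon--Labourie \cite{BFL92} and Besson--Courtois--Gallot
\cite{BCG95}.  Ledrappier and Shu \cite{LS14} extended Theorem~\ref{thm:led}
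to manifolds without focal points, and Zimmer \cite{Zim12} extended it to
visibility manifolds without conjugate points.

Our results say that, under (A) or (B), equality in either of the first two
inequalities of \eqref{eq:chain} already forces equality in all four.  We prove
nothing about the third equality, \(\hBr=\ell\,\hvol\).

\subsection*{Outline of the proof}

Put \(h=2\sqrt{\lambda_1(\wti M)}\) and assume \(\hiso(\wti M)=h\).  The goal
is to find Busemann functions satisfying
\begin{equation}\label{eq:goal}
  |\nabla B|=1,\qquad\Delta B=h.
\end{equation}
We follow \cite{JZ26} in splitting the spectral excess into defects and in
rewriting one defect as an \(L^1\) transport equation.  In \cite{JZ26} the
defects are measured against a Busemann function, which is possible because
of the curvature bound.  We measure them against a ground state, and recover
the Busemann functions afterwards.

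\begin{enumerate}[label=\textup{(\arabic*)}]
\item Section~\ref{sec:defects} shows that the logarithmic gradient of any
ground state has almost constant length where a minimizing sequence carries
its mass.

\item Section~\ref{sec:localization} passes from this averaged statement to a
pointwise one by Liouville's theorem.  It gives a solution of \eqref{eq:goal}
with no assumption on the curvature or the group.

\item Section~\ref{sec:recurrence} proves a recurrence property of the
gradient flow of that solution.

\item Section~\ref{sec:nonpositive} combines recurrence with convexity and
rank rigidity to prove Theorem~\ref{thm:main} under (A).

\item Section~\ref{sec:hyperbolic} treats (B).  Recurrence and Harnack's
inequality attach one solution of \eqref{eq:goal} to each point of the Gromov
boundary.  For topological reasons, the gradients of these solutions fill
every unit tangent sphere.

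\item Section~\ref{sec:entropy} shows that \(4\lambda_1=\hBr\) implies
equality in \eqref{eq:cheeger}.
\end{enumerate}

\section{Ground states and the Cheeger defects}\label{sec:defects}

Sections~\ref{sec:defects}--\ref{sec:recurrence} use no curvature condition.
In them, \(X\) is a connected complete noncompact Riemannian manifold with base
point \(o\), and \(D(x,r)\) denotes a metric ball.  We fix a group \(G\) of
isometries, not necessarily discrete, such that \(G\cdot D(o,r_0)=X\) for some
\(r_0\).  When such a group exists, we call \(X\) \emph{cocompact}.  We write
\[
  h=h(X)=2\sqrt{\lambda_1(X)},
  \qquad
  \gamma^*f=f\circ\gamma-f(\gamma o)\quad(\gamma\in G).
\]
Integrals are taken over \(X\) against \(dV\) unless stated otherwise.

\subsection{Potentials}

The equation \(\Delta\psi=-\lambda_1(X)\psi\) has a positive smooth solution
on \(X\) (see \cite{Sul87}).  In terms of \(\varphi=-2\log\psi\), it reads
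\begin{equation}\label{eq:potential}
  \Delta\varphi=\tfrac12\bigl(h^2+|\nabla\varphi|^2\bigr).
\end{equation}

\begin{definition}
A \emph{potential} is a smooth solution of \eqref{eq:potential} on \(X\).
\end{definition}

By cocompactness, the constants in the Harnack and Schauder estimates on unit
balls do not depend on the center.  Hence \(|\nabla^k\varphi|\leq C_k\) for
all \(k\geq1\) and all potentials \(\varphi\).  The potentials vanishing at
\(o\) therefore form a compact subset of \(C^\infty_\loc(X)\), and this set is
preserved by each \(\gamma^*\).

We will often use the following consequence of the divergence theorem.  If
\(|\nabla f|\leq a\) and \(\Delta f\geq b\) on \(X\) for constants \(a,b\), then
\begin{equation}\label{eq:flux}
  b\leq a\,\hiso(X).
\end{equation}

\subsection{Two square identities}

\begin{lemma}\label{lem:squares}
For every potential \(\varphi\) and every \(u\in C_c^\infty(X)\),
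\begin{align}
  \int\bigl(4|\nabla u|^2-h^2u^2\bigr)
  &=\int|2\nabla u+u\nabla\varphi|^2\label{eq:square1}\\
  &=\int\bigl(2|\nabla u|-h|u|\bigr)^2
    +2h\int\bigl(|\nabla(u^2)|-hu^2\bigr).\label{eq:square2}
\end{align}
\end{lemma}

\begin{proof}
Expanding the square and integrating the cross term by parts gives
\[
  \int|2\nabla u+u\nabla\varphi|^2
  =\int4|\nabla u|^2+\int u^2\bigl(|\nabla\varphi|^2-2\Delta\varphi\bigr).
\]
Now \eqref{eq:potential} yields \eqref{eq:square1}.  Since
\(|\nabla(u^2)|=2|u||\nabla u|\), the integrands in \eqref{eq:square2} add up
pointwise to \(4|\nabla u|^2-h^2u^2\).
\end{proof}

The first identity is the classical ground-state transform.  The second is
Cheeger's argument with its remainder retained.

\subsection{Vanishing of the defects}

\begin{definition}
Let \(\varphi\in C^1(X)\) have bounded gradient.  A sequence of nonnegative
functions \(\rho_j\in C^1(X)\) with \(\int\rho_j=1\) is \emph{adapted} to
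\(\varphi\) if
\[
  \|\nabla\rho_j+\rho_j\nabla\varphi\|_{L^1(X)}\longrightarrow0.
\]
\end{definition}

\begin{proposition}\label{prop:defects}
Let \(u_j\in C_c^\infty(X)\) satisfy \(\int u_j^2=1\) and
\(\int|\nabla u_j|^2\to\lambda_1(X)\).  Put \(\rho_j=u_j^2\), and let
\(\varphi\) be any potential.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The sequence \(\rho_j\) is adapted to \(\varphi\).
\item If \(\hiso(X)=h\), then \(\int(|\nabla\varphi|-h)^2\rho_j\to0\).
\end{enumerate}
\end{proposition}

\begin{proof}
Put \(R_j=2\nabla u_j+u_j\nabla\varphi\).  By \eqref{eq:square1},
\(R_j\to0\) in \(L^2\).  Since
\(\nabla\rho_j+\rho_j\nabla\varphi=u_jR_j\), part (i) follows from the
Cauchy--Schwarz inequality.

If \(\hiso(X)=h\), the coarea formula shows that the last integral in
\eqref{eq:square2} is nonnegative.  Hence \(2|\nabla u_j|-h|u_j|\to0\) in
\(L^2\).  Part (ii) now follows from
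\[
  |u_j|\,\bigl||\nabla\varphi|-h\bigr|
  \leq|R_j|+\bigl|2|\nabla u_j|-h|u_j|\bigr|.\qedhere
\]
\end{proof}

\section{Localization and the equality criterion}\label{sec:localization}

A nonnegative function whose averages against an adapted sequence tend to zero
must be small on arbitrarily large balls.  The next lemma proves this.  It
does the work done in \cite{JZ26} by the stationary measure of a leafwise
diffusion.

\begin{lemma}\label{lem:localization}
Let \(\rho_j\) be adapted to \(\varphi\).  Let \(F\geq0\) be a bounded Borel
function with \(\int F\rho_j\to0\).  Then there are \(\gamma_k\in G\) such
that \(F\circ\gamma_k\to0\) in \(L^1_\loc(X)\).
\end{lemma}

\begin{proof}
Put \(L=\sup|\nabla\varphi|\) and \(E_j=|\nabla\rho_j+\rho_j\nabla\varphi|\),
so that \(|\nabla\rho_j|\leq L\rho_j+E_j\).  Let \(c_v\) be the geodesic with
initial vector \(v\in SX\).  For \(t\geq0\), Gronwall's inequality gives
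\[
  \rho_j(c_v(t))\leq e^{Lt}
  \Bigl(\rho_j(c_v(0))+\int_0^tE_j(c_v(s))\,ds\Bigr).
\]
Multiply by \(F(c_v(0))\) and integrate against the Liouville measure \(dv\),
normalized to project to \(dV\).  This measure is invariant under the geodesic
flow and under \(v\mapsto-v\).  We obtain
\begin{equation}\label{eq:liouville}
  \int_{SX}\rho_j(c_v(0))F(c_v(t))\,dv
  \leq e^{Lt}\Bigl(\int F\rho_j+t\|F\|_\infty\|E_j\|_{L^1}\Bigr).
\end{equation}

Fix \(k\geq1\).  The Ricci curvature of \(X\) is bounded below.  By Bishop's
comparison theorem in polar coordinates, there is a constant \(C(k)\) such
that, for all \(x\),
\[
  \int_{D(x,k)}F\,dV\leq C(k)\int_0^k\int_{S_xX}F(c_v(t))\,dv\,dt .
\]
Integrating \eqref{eq:liouville} over \(0\leq t\leq k\) therefore shows that
\[
  \int_X\rho_j(x)\Bigl(\int_{D(x,k)}F\,dV\Bigr)dV(x)\longrightarrow0
  \qquad(j\to\infty).
\]
Since \(\int\rho_j=1\), some point \(x_k\) satisfies
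\(\int_{D(x_k,k)}F\,dV\leq1/k\).  Choose \(\gamma_k\in G\) with
\(d(\gamma_ko,x_k)\leq r_0\).  The integral of \(F\circ\gamma_k\) over
\(D(o,k-r_0)\) is then at most \(1/k\).
\end{proof}

\begin{proposition}\label{prop:criterion}
The equality \(\hiso(X)=h\) holds if and only if some potential satisfies
\(|\nabla\varphi|\equiv h\).  In that case, every potential \(\varphi\) has
translates \(\gamma_k^*\varphi\) converging in \(C^\infty_\loc\) to a
potential with this property.
\end{proposition}

\begin{proof}
Suppose that \(\hiso(X)=h\), and let \(\varphi\) be a potential.  By
Proposition~\ref{prop:defects}, Lemma~\ref{lem:localization} applies to
\(F=(|\nabla\varphi|-h)^2\).  A subsequence of \(\gamma_k^*\varphi\) converges
to a potential \(\varphi'\).  Since \(F\circ\gamma_k\to0\) in \(L^1_\loc\), we
have \(|\nabla\varphi'|\equiv h\).

Conversely, if a potential has \(|\nabla\varphi|\equiv h\), then
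\(\Delta\varphi=h^2\).  Hence \(\hiso(X)\geq h\), by \eqref{eq:flux} if
\(h>0\) and trivially if \(h=0\).  The reverse inequality is
\eqref{eq:cheeger}.
\end{proof}

Because the initial potential is arbitrary, the criterion passes to the
factors of a product.

\begin{corollary}\label{cor:product}
Let \(X=X_1\times\dots\times X_n\) be a Riemannian product of cocompact
manifolds.  If \(\hiso(X)=h(X)\), then \(\hiso(X_i)=h(X_i)\) for every \(i\).
\end{corollary}

\begin{proof}
Let \(G\) be the product of the isometry groups of the factors, and put
\(h_i=h(X_i)\).  The bottom spectrum is additive, so \(h^2=\sum h_i^2\).  Thus
a sum of potentials on the factors is a potential on \(X\).  Every limit of its
translates is again such a sum.  Proposition~\ref{prop:criterion} therefore
gives potentials \(\varphi_i\) on \(X_i\) with
\(\sum|\nabla\varphi_i|^2\equiv h^2\).

The summands depend on different variables, so each \(|\nabla\varphi_i|\) is a
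constant \(a_i\).  By \eqref{eq:potential}, \eqref{eq:flux} and
\eqref{eq:cheeger},
\[
  \tfrac12(h_i^2+a_i^2)\leq a_i\,\hiso(X_i)\leq a_ih_i.
\]
Hence \(a_i=h_i\), and Proposition~\ref{prop:criterion} applies to \(X_i\).
\end{proof}

\section{The gradient flow and recurrence}\label{sec:recurrence}

Assume in this section that \(\hiso(X)=h>0\), and set
\[
  \mc B=\{B\in C^\infty(X):|\nabla B|=1,\ \Delta B=h,\ B(o)=0\}.
\]
The functions \(hB\), \(B\in\mc B\), are exactly the potentials that vanish at
\(o\) and have gradient of length \(h\).  Thus \(\mc B\) is nonempty by
Proposition~\ref{prop:criterion}.  It is compact in \(C^\infty_\loc\) and
invariant under \(G\).

For \(B\in\mc B\), let \(\Phi_t\) be the flow of \(-\nabla B\), which is
complete.  Put \(\sigma_x(t)=\Phi_t(x)\).  Then \(\sigma_x\) has unit speed and
\[
  B(\sigma_x(t))=B(x)-t.
\]
Since \(B\) is \(1\)-Lipschitz, \(\sigma_x\) is a geodesic that minimizes on
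all of \(\R\).  We call these geodesics the \emph{lines of \(B\)}.  They depend
continuously on \((B,x)\), uniformly on bounded time intervals.  The flow
associated with \(\gamma^*B\) is \(\gamma^{-1}\Phi_t\gamma\).  Finally,
\(\Delta B=h\) means that \(\Phi_t\) has constant Jacobian \(e^{-ht}\).

Poincar\'e's recurrence theorem says that a bounded function cannot increase
along a flow preserving a finite measure.  The following version applies to
\(\Phi_t\).

\begin{proposition}\label{prop:recurrence}
Let \(B\in\mc B\), and let \(f\) be a bounded Borel function such that
\(F:=f\circ\Phi_1-f\geq0\).  Then there are \(\gamma_k\in G\) and
\(B'\in\mc B\) with
\[
  F\circ\gamma_k\to0\ \text{ in }L^1_\loc(X),
  \qquad
  \gamma_k^*B\to B'.
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:defects}(i), there are compactly supported \(\rho_j\)
adapted to \(hB\).  The pushforward of \(\rho_j\,dV\) under \(\Phi_t\) has
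density \(\rho_j^t=e^{ht}\rho_j\circ\Phi_{-t}\), and
\[
  \partial_t\rho_j^t
  =e^{ht}\,\langle\nabla\rho_j+h\rho_j\nabla B,\nabla B\rangle\circ\Phi_{-t}.
\]
Changing variables gives
\(\|\partial_t\rho_j^t\|_{L^1}\leq\|\nabla\rho_j+h\rho_j\nabla B\|_{L^1}\).
Therefore
\[
  \int F\rho_j=\int f\,(\rho_j^1-\rho_j)
  \leq\|f\|_\infty\|\nabla\rho_j+h\rho_j\nabla B\|_{L^1}\longrightarrow0.
\]
Apply Lemma~\ref{lem:localization}, and use the compactness of \(\mc B\) to
pass to a subsequence.
\end{proof}

\section{Rigidity in nonpositive curvature}\label{sec:nonpositive}

\subsection{Rank one factors}

Let \(X\) be a cocompact Hadamard manifold.  For \(\zeta\in\partial_\infty X\),
let \(b_\zeta\) be the Busemann function with \(b_\zeta(o)=0\).  It is convex
and \(C^2\), with unit gradient and bounded Hessian (see \cite{HI77}).  The map
\(\zeta\mapsto b_\zeta\) is continuous for locally uniform convergence, and
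\(\gamma^*b_\zeta=b_{\gamma^{-1}\zeta}\).

\begin{proposition}\label{prop:rankone}
Suppose that \(G\) acts minimally on \(\partial_\infty X\), and that some
\(\zeta_0\in\partial_\infty X\) is joined by a geodesic to every other boundary
point.  If \(\hiso(X)=h\), then \(\Delta b_\zeta\equiv h\) for every \(\zeta\),
and \(\hvol(X)\leq h\).
\end{proposition}

\begin{proof}
The set of \(\zeta\) with \(\Delta b_\zeta\equiv h\) is \(G\)-invariant.  It is
closed, because the equation passes to locally uniform limits in the sense of
distributions.  By minimality, the first assertion follows once this set is
shown to be nonempty.  Fix any Busemann function \(b\).

\smallskip
\noindent\emph{The case \(h=0\).}
The zero function is then a potential, so there are compactly supported
\(\rho_j\) adapted to it.  Hence
\(\int\rho_j\Delta b=-\int\langle\nabla\rho_j,\nabla b\rangle\to0\).
Lemma~\ref{lem:localization} with \(F=\Delta b\) gives
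\(\Delta(\gamma_k^*b)\to0\) in \(L^1_\loc\).  Any subsequential limit of
\(\gamma_k^*b\) is a harmonic Busemann function.

\smallskip
\noindent\emph{The case \(h>0\).}
Take \(B\in\mc B\) and put \(f=b-b\circ\Phi_{-1}\).  Then \(|f|\leq1\), and
convexity of \(b\) gives
\[
  F=f\circ\Phi_1-f=b\circ\Phi_1-2b+b\circ\Phi_{-1}\geq0.
\]
Apply Proposition~\ref{prop:recurrence}, and pass to a subsequence along which
\(\gamma_k^*b\) converges to some \(b_{\zeta'}\).  The function
\(F\circ\gamma_k\) is the same second difference formed from the pair
\((\gamma_k^*B,\gamma_k^*b)\).  It converges locally uniformly to the second
difference formed from \((B',b_{\zeta'})\), which therefore vanishes
identically.  Since \(b_{\zeta'}\) is convex, it is affine along every line of
\(B'\).

Let \(\mc P\subset\mc B\times\partial_\infty X\) be the set of pairs
\((B,\zeta)\) such that \(b_\zeta\) is affine along every line of \(B\).  It is
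compact, \(G\)-invariant and nonempty.  By minimality it projects onto
\(\partial_\infty X\), so it contains a pair \((B,\zeta_0)\).

Consider a line \(\sigma_x\) of this \(B\).  If \(\sigma_x(+\infty)=\zeta_0\),
then \(b_{\zeta_0}\circ\sigma_x\) has slope \(-1\).  Otherwise there is a
unit-speed geodesic \(c\) from \(\zeta_0\) to \(\sigma_x(+\infty)\).  The
function \(b_{\zeta_0}\circ c\) has slope \(1\), and \(d(c(t),\sigma_x(t))\) is
bounded for \(t\geq0\).  So the affine function \(b_{\zeta_0}\circ\sigma_x\)
also has slope \(1\).  In both cases
\(\langle\nabla b_{\zeta_0},\nabla B\rangle(x)=\pm1\).  By continuity the sign
does not depend on \(x\), and hence \(b_{\zeta_0}=\pm B\).  The minus sign is
excluded by \(\Delta b_{\zeta_0}\geq0\) and \(h>0\).  Thus
\(\Delta b_{\zeta_0}\equiv h\).

\smallskip
\noindent\emph{The volume bound.}
Let \(c\) be a unit-speed geodesic with \(c(0)=o\), and put
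\(b=b_{c(-\infty)}\).  In a parallel frame of \(\dot c^\perp\), let \(U\) solve
\(U'=(\nabla^2b)U\) with \(U(0)=I\).  This is the Jacobi tensor of the flow of
\(\nabla b\).  It satisfies \(\det U(t)=e^{ht}\), and convexity of \(b\) gives
\(U^*U\geq I\) for \(t\geq0\).  Since \(U'U^{-1}\) is symmetric,
\[
  A(t)=U(t)\int_0^t(U^*U)^{-1}(s)\,ds
\]
is the Jacobi tensor with \(A(0)=0\) and \(A'(0)=I\).  The volume density in
polar coordinates is therefore \(\det A(t)\leq t^{\dim X-1}e^{ht}\).
\end{proof}

\subsection{Completion of the proof under (A)}

We use the following form of rank rigidity.  Let \(M\) be closed with
\(\sec_g\leq0\), and let \(Y\) be an irreducible de~Rham factor of \(\wti M\)
that is not a symmetric space.  Then \(Y\) has rank one (see \cite{Bal85} and
\cite{BS87}).  By a theorem of Eberlein, it admits a discrete cocompact group
of isometries (see \cite[Theorem~3.3]{Kni97} and \cite[Section~2.3]{Led11}).
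Such a group acts minimally on \(\partial_\infty Y\).  It contains an element
whose axis bounds no flat half-plane, and each endpoint of that axis is joined
by a geodesic to every other boundary point (see \cite[Section~2]{Bal82} and
\cite[Section~III.3]{Bal95}).

\begin{proof}[Proof of Theorem~\ref{thm:main} under \textup{(A)}]
Suppose first that \(\wti M\) is symmetric.  If it is Euclidean, every term of
\eqref{eq:chain} vanishes.  Otherwise, a Busemann function in the direction of
the half-sum of the positive roots has constant Laplacian \(\hvol\) (see
\cite{PS04} and \cite{Wan13}).  Then \eqref{eq:flux} gives
\(\hiso\geq\hvol\).  In both cases all the inequalities in \eqref{eq:chain} are
equalities.

Now suppose that \(\hiso(\wti M)=h(\wti M)\), and write the de~Rham
decomposition as \(\wti M=X_1\times\dots\times X_n\).  Every factor is
cocompact, so Corollary~\ref{cor:product} gives \(\hiso(X_i)=h(X_i)\).  If
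\(X_i\) is not symmetric, Proposition~\ref{prop:rankone} yields
\(\hvol(X_i)\leq h(X_i)\).  If \(X_i\) is symmetric or Euclidean, the same
bound follows from \(\hvol\leq\hiso\leq h\) as above.  Both \(\hvol^2\) and
\(\lambda_1\) are additive under products.  Hence
\[
  \hvol(\wti M)^2=\sum_i\hvol(X_i)^2\leq\sum_ih(X_i)^2=4\lambda_1(\wti M).
\]
By \eqref{eq:chain} this is an equality, and Theorem~\ref{thm:led} shows that
\((M,g)\) is locally symmetric.
\end{proof}

\section{Rigidity for hyperbolic fundamental groups}\label{sec:hyperbolic}

Assume (B), and take \(X=\wti M\) and \(G=\Gamma=\pi_1(M)\).  The metric is now
arbitrary and may a priori have conjugate points.  The group \(\Gamma\) is
torsion-free of cohomological dimension \(m\geq2\), so it is a non-elementary
hyperbolic group.  It therefore acts minimally on the Gromov boundary
\(\partial_\infty X\).  It is also nonamenable, so \(h>0\) by Brooks's theorem
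\cite{Bro81}.

In this section, rays and lines are minimizing and have unit speed.  Since
\(X\) is Gromov hyperbolic, the two endpoints of a line are distinct, and there
is a constant \(C_0\) with the following properties (see
\cite[Chapter~III.H]{BH99}).
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item If rays \(\sigma_k\) converge locally uniformly to \(\sigma\) and
\(t_k\to\infty\), then \(\sigma_k(t_k)\to\sigma(\infty)\).  The value
\(t_k=\infty\) is allowed.

\item Two rays \(\sigma,\sigma'\) with the same endpoint pass within distance
\(C_0\) of each other.  If also \(d(\sigma(0),\sigma'(0))\leq1\), then
\(d(\sigma(t),\sigma'(t))\leq C_0\) for all \(t\geq0\).

\item If \(\sigma(\tau)\) is a point of the line \(\sigma\) nearest to \(z\),
then the Gromov product satisfies
\((z\,|\,\sigma(\tau))_{\sigma(0)}\geq|\tau|-C_0\).
\end{enumerate}

In the next two subsections we assume that \(\hiso(X)=h\).

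\subsection{Solutions with a single endpoint}

Let \(\mc B_0\) be the set of \(B\in\mc B\) whose lines all have the same
forward endpoint.  Denote that endpoint by \(e(B)\).

\begin{lemma}\label{lem:endpoint}
The set \(\mc B_0\) is nonempty.
\end{lemma}

\begin{proof}
Take \(B\in\mc B\).  Let \(\tau(x)\) be the smallest minimizer of the proper
function \(t\mapsto d(o,\sigma_x(t))\).  The function \(\tau\) is lower
semicontinuous, and \(\tau\circ\Phi_1=\tau-1\).  For \(f=-\arctan\tau\) we have
\[
  F=f\circ\Phi_1-f=\arctan\tau-\arctan(\tau-1)>0.
\]
Apply Proposition~\ref{prop:recurrence}.  After passing to a subsequence,
\(F\circ\gamma_k\to0\) almost everywhere, and the points
\(z_k=\gamma_k^{-1}o\) converge to some \(\xi\in X\cup\partial_\infty X\).  In
particular, \(\tau_k(x):=\tau(\gamma_kx)\) satisfies \(|\tau_k(x)|\to\infty\)
for almost every \(x\).

Fix such an \(x\).  Let \(\sigma_x^k\) and \(\sigma'_x\) be the lines of
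\(\gamma_k^*B\) and \(B'\) through \(x\).  Then \(\sigma_x^k(\tau_k(x))\) is a
point of \(\sigma_x^k\) nearest to \(z_k\).  By (H1), a subsequence of these
points converges to \(\sigma'_x(+\infty)\) or to \(\sigma'_x(-\infty)\).  By
(H3), their Gromov products with \(z_k\) tend to infinity.  Hence \(\xi\) is an
endpoint of \(\sigma'_x\).

The sets \(X^\pm=\{x:\sigma'_x(\pm\infty)=\xi\}\) are disjoint, and they are
closed by (H1).  Their union has full measure and is therefore all of \(X\).
By connectedness, \(X^+=X\) or \(X^-=X\).

Suppose that \(X^-=X\), and let \(\Phi'_t\) be the flow of \(-\nabla B'\).
Then (H2) gives
\[
  \Phi'_{-t}\bigl(D(o,1)\bigr)\subset D\bigl(\sigma'_o(-t),C_0+1\bigr)
  \qquad(t\geq0).
\]
The left side has volume \(e^{ht}\vol D(o,1)\), whereas the right side has
bounded volume.  This is impossible, so \(X^+=X\) and \(B'\in\mc B_0\).
\end{proof}

The uniqueness statement in the next lemma is in the spirit of Ancona's
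description of the Martin boundary \cite{Anc90}.  Here it has a short direct
proof.

\begin{lemma}\label{lem:unique}
The map \(e\colon\mc B_0\to\partial_\infty X\) is a homeomorphism.
\end{lemma}

\begin{proof}
By (H1), the set \(\mc B_0\) is closed in \(\mc B\) and \(e\) is continuous.
Moreover, \(\mc B_0\) is \(\Gamma\)-invariant and
\(e(\gamma^*B)=\gamma^{-1}e(B)\).  The image of \(e\) is thus compact,
invariant and nonempty, so it is all of \(\partial_\infty X\).  It remains to
prove injectivity.

Suppose that \(e(B)=e(B')\).  The difference \(w=B-B'\) is harmonic and
\(2\)-Lipschitz.  It is nonincreasing along the lines \(\sigma\) of \(B\), and
nondecreasing along the lines \(\sigma'\) of \(B'\).  Given \(x,y\in X\),
property (H2) provides points \(\bar x=\sigma_x(t)\) and
\(\bar y=\sigma'_y(s)\), with \(s,t\geq0\), such that
\(d(\bar x,\bar y)\leq C_0\).  Then
\[
  w(y)\leq w(\bar y)\leq w(\bar x)+2C_0\leq w(x)+2C_0.
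\]
So \(w\) is bounded, and \(w_0=w-\inf w\) is a nonnegative harmonic function.
Harnack's inequality gives a constant \(C_1\), independent of \(x\) and \(y\),
such that
\[
  w_0(y)\leq w_0(\bar y)\leq C_1w_0(\bar x)\leq C_1w_0(x).
\]
Taking the infimum over \(x\) gives \(w_0(y)=0\).  Hence \(w\) is constant, and
\(w(o)=0\) shows that \(B=B'\).
\end{proof}

We write \(B_\xi=e^{-1}(\xi)\).

\subsection{From the boundary to all geodesics}

\begin{proposition}\label{prop:harmonic}
The manifold \(X\) has no conjugate points.  The Busemann function of every ray
equals some \(B_\xi\) up to an additive constant.
\end{proposition}

\begin{proof}
Fix \(x\in X\) and consider the continuous map
\[
  \Theta_x\colon\partial_\infty X\longrightarrow S_xX,
  \qquad \Theta_x(\xi)=-\nabla B_\xi(x).
\]
The geodesic with initial vector \(\Theta_x(\xi)\) is a line of \(B_\xi\), so
it ends at \(\xi\).  Hence \(\Theta_x\) is injective, and it embeds
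\(\partial_\infty X\) in an \((m-1)\)-sphere.

The theorem of Bestvina and Mess \cite[Corollary~1.3]{BM91} and Poincar\'e
duality on the contractible manifold \(X\) give
\[
  \check H^{m-1}(\partial_\infty X;\Z)
  \cong H^m(\Gamma;\Z\Gamma)\cong H^m_c(X;\Z)\cong\Z .
\]
By Alexander duality, \(\check H^{m-1}\) vanishes for every proper compact
subset of \(S^{m-1}\).  So \(\Theta_x\) is onto.  Every geodesic of \(X\) is
therefore a line of some \(B_\xi\).  In particular it minimizes on all of
\(\R\), and there are no conjugate points.

Let \(c\) be the ray from \(x\) with initial vector \(\Theta_x(\xi)\), and let
\(b(y)=\lim_{t\to\infty}\bigl(d(y,c(t))-t\bigr)\).  Since \(B_\xi\) is
\(1\)-Lipschitz and \(B_\xi(c(t))=B_\xi(x)-t\), we have
\(b\geq B_\xi-B_\xi(x)\).

For the reverse inequality, fix \(y\).  For large integers \(k\), the segment
from \(y\) to \(c(k)\) lies on a line of some \(B_{\xi_k}\).  Therefore
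\[
  d(y,c(k))=B_{\xi_k}(y)-B_{\xi_k}(c(k))\leq B_{\xi_k}(y)-B_{\xi_k}(x)+k.
\]
Pass to a subsequence with \(\xi_k\to\xi'\).  The lines of \(B_{\xi_k}\)
through \(y\) converge to the line of \(B_{\xi'}\) through \(y\).  By (H1),
\(c(k)\to\xi'\), and so \(\xi'=\xi\).  Letting \(k\to\infty\) gives
\(b(y)\leq B_\xi(y)-B_\xi(x)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} under \textup{(B)}]
Suppose that \(\hiso(X)=h\).  By Proposition~\ref{prop:harmonic}, \(M\) has no
conjugate points, and every Busemann function is smooth with Laplacian \(h\).
Theorem~\ref{thm:zim} shows that \((M,g)\) is locally symmetric.

Conversely, a contractible symmetric space has no compact factor, so it is
nonpositively curved.  Equality then follows from case (A).
\end{proof}

\subsection{The role of the hypotheses}\label{subsec:role}

Neither half of condition (B) can be omitted, and a compact quotient cannot be
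replaced by a cocompact isometry group.

\begin{example}
Let \(N^n\) be a closed hyperbolic manifold.  Let \(Q\) be \(S^2\) or \(T^2\)
with a metric of nonconstant curvature, and put \(M=N\times Q\).  Since
\(\lambda_1(\wti Q)=0\), we have \(4\lambda_1(\wti M)=(n-1)^2\).  A Busemann
function of \(\bH^n\), pulled back to \(\wti M\), has unit gradient and
Laplacian \(n-1\).  By \eqref{eq:flux}, equality holds in \eqref{eq:cheeger},
although \(M\) is not locally symmetric.

For \(Q=S^2\), the group \(\pi_1(M)\) is hyperbolic.  For \(Q=T^2\), the
manifold \(M\) is aspherical and even admits a metric of nonpositive curvature.
\end{example}

\begin{example}
The metric \(dt^2+e^{2t}dx^2+e^{4t}dy^2\) on \(\R^3\) is homogeneous, has
curvature in \([-4,-1]\), and is not symmetric.  Since \(\Delta t=3\), its
Cheeger constant is at least \(3\).  Fix nonzero \(\chi\in C_c^\infty((1,2))\)
and \(\eta\in C_c^\infty(\R^2)\).  The Rayleigh quotients of
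\(\chi(t/R)\,e^{-3t/2}\,\eta(x,y)\) tend to \(9/4\) as \(R\to\infty\).  So
equality holds in \eqref{eq:cheeger}.  This is an instance of the computation
for solvable groups in \cite{PS04}.
\end{example}

The argument above does not cover arbitrary metrics in higher rank.
Proposition~\ref{prop:criterion} and Proposition~\ref{prop:recurrence} still
apply, but we have no substitute for (H1)--(H3).

\begin{problem}
Let \(M\) be a closed manifold admitting a locally symmetric metric of
noncompact type and rank at least two.  If an arbitrary metric \(g\) on \(M\)
satisfies \(\hiso(\wti M)^2=4\lambda_1(\wti M)\), must \(g\) be locally
symmetric?
\end{problem}

\section{The entropy of Brownian motion}\label{sec:entropy}

The following implication needs neither (A) nor (B).  Its proof uses time
averages of the heat kernel, as in \cite{Led10}, in place of a compactly
supported minimizing sequence.

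\begin{proposition}\label{prop:entropy}
Let \(X\) be the universal cover of a closed manifold with infinite fundamental
group.  If \(\hBr(X)=4\lambda_1(X)\), then \(\hiso(X)^2=4\lambda_1(X)\).
\end{proposition}

\begin{proof}
Put \(S(t)=-\int p_t\log p_t\).  We use the standard facts that \(\int p_t=1\)
and
\[
  S'(t)=I(t):=\int\frac{|\nabla p_t|^2}{p_t}<\infty
\]
(see \cite{Kai86} and \cite{Wan08}).  In particular, \(\nabla p_t\in L^1\).
Each integration by parts below concerns an integrable vector field with
integrable divergence, so it is justified by Gaffney's theorem \cite{Gaf54}.

Let \(\varphi\) be a potential.  By \eqref{eq:potential},
\[
  \int\frac{|\nabla p_t+p_t\nabla\varphi|^2}{p_t}
  =I(t)+\int p_t\bigl(|\nabla\varphi|^2-2\Delta\varphi\bigr)=I(t)-h^2.
\]
Set
\[
  \rho_T=\frac1T\int_1^{T+1}p_t\,dt,
  \qquad
  R_T=\nabla\rho_T+\rho_T\nabla\varphi .
\]
The Cauchy--Schwarz inequality gives
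\[
  \|R_T\|_{L^1}^2\leq\frac{S(T+1)-S(1)}{T}-h^2
  \longrightarrow\hBr(X)-h^2=0 .
\]
Thus \(\rho_T\) is adapted to \(\varphi\) as \(T\to\infty\).  The heat equation
gives \(\Delta\rho_T=(p_{T+1}-p_1)/T\), so
\(\|\Delta\rho_T\|_{L^1}\leq2/T\).

The function \(f=|\nabla\varphi|^2-h^2\) is bounded and has bounded gradient.
By \eqref{eq:potential}, \(|\nabla\varphi|^2-\Delta\varphi=f/2\).  Therefore
\[
  \diver R_T=\Delta\rho_T+\langle R_T,\nabla\varphi\rangle-\tfrac12f\rho_T.
\]
Multiplying by \(f\) and integrating, we find
\[
  \frac12\int f^2\rho_T
  =\int f\Delta\rho_T+\int\langle R_T,f\nabla\varphi+\nabla f\rangle
  \longrightarrow0.
\]
By Lemma~\ref{lem:localization} with \(F=f^2\), a sequence of translates of
\(\varphi\) converges to a potential with gradient of constant length \(h\).
Proposition~\ref{prop:criterion} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
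If \(4\lambda_1=\hBr\), then Proposition~\ref{prop:entropy} and
Theorem~\ref{thm:main} show that \((M,g)\) is locally symmetric.  Conversely,
a locally symmetric metric satisfying (A) or (B) is nonpositively curved.  We
saw in Section~\ref{sec:nonpositive} that \eqref{eq:chain} then consists of
equalities.
\end{proof}

\appendix

\section{The \texorpdfstring{\(p\)}{p}-Laplacian dichotomy}\label{app:p}

We return to an arbitrary cocompact manifold \(X\).  The infimum defining
\(\lambda_{1,p}\) is unchanged if it is taken over nonnegative functions in
\(C_c^1(X)\).

\subsection{Nonlinear potentials and critical sequences}

Fix \(q>1\).  The equation
\(\diver(|\nabla\psi|^{q-2}\nabla\psi)=-\lambda_{1,q}(X)\psi^{q-1}\) has a
positive weak solution on \(X\).  It is obtained as a limit of Dirichlet
eigenfunctions on an exhaustion, normalized at \(o\), using Harnack's
inequality \cite{Tru67} and the interior \(C^{1,\alpha}\) estimate
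\cite{Tol84}.  In terms of \(\varphi=-q\log\psi\), the equation becomes
\begin{equation}\label{eq:qpotential}
  \diver\bigl(|\nabla\varphi|^{q-2}\nabla\varphi\bigr)
  =\frac1q\Lambda_q^q+\frac{q-1}{q}|\nabla\varphi|^q .
\end{equation}
We call a \(C^1\) weak solution of \eqref{eq:qpotential} a
\emph{\(q\)-potential}.  The two estimates just quoted are uniform by
cocompactness.  Hence the \(q\)-potentials have uniformly bounded gradients,
and those vanishing at \(o\) form a compact subset of \(C^1_\loc(X)\).

The next lemma is the counterpart of \cite[Proposition~A.3]{JZ26}, with a
\(q\)-potential in place of a Busemann function.

\begin{lemma}\label{lem:qdefect}
Let \(0\leq u_j\in C_c^1(X)\) satisfy \(\int u_j^q=1\) and
\(\int|\nabla u_j|^q\to\lambda_{1,q}(X)\).  For every \(q\)-potential
\(\varphi\),
\[
  R_j:=q\nabla u_j+u_j\nabla\varphi\longrightarrow0\quad\text{in }L^q.
\]
Consequently, \(\rho_j=u_j^q\) is adapted to \(\varphi\), and
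\(\int|\nabla\varphi|^q\rho_j\to\Lambda_q^q\).
\end{lemma}

\begin{proof}
For vectors \(y,z\), set
\[
  \mc G(y,z)=|y|^q+(q-1)|z|^q-q|z|^{q-2}\langle z,y\rangle .
\]
By strict convexity of \(|\cdot|^q\), this is nonnegative and vanishes only for
\(y=z\).  Homogeneity and compactness give, for each \(\varepsilon>0\), a
constant \(C_\varepsilon\) with
\[
  |y-z|^q\leq\varepsilon\bigl(|y|^q+|z|^q\bigr)+C_\varepsilon\,\mc G(y,z).
\]
Take \(y=q\nabla u_j\) and \(z=-u_j\nabla\varphi\), both of which are bounded
in \(L^q\).  Testing \eqref{eq:qpotential} with \(u_j^q\) gives
\[
  \int\mc G(q\nabla u_j,-u_j\nabla\varphi)
  =q^q\int|\nabla u_j|^q-\Lambda_q^q\longrightarrow0.
\]
Hence \(R_j\to0\) in \(L^q\).  The remaining claims follow from
\(\nabla\rho_j+\rho_j\nabla\varphi=u_j^{q-1}R_j\) and
\(\|q\nabla u_j\|_{L^q}\to\Lambda_q\).
\end{proof}

\subsection{The dichotomy and the equality case}

\begin{proposition}\label{prop:dichotomy}
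On every cocompact manifold \(X\), the function \(p\mapsto\Lambda_p(X)\) is
either constant or strictly increasing on \([1,\infty)\).
\end{proposition}

\begin{proof}
\emph{Monotonicity.}
Let \(1\leq p<q\), and use the notation of Lemma~\ref{lem:qdefect}.  The
functions \(w_j=u_j^{q/p}\) belong to \(C_c^1(X)\), have unit \(L^p\) norm, and
satisfy
\[
  p\nabla w_j=u_j^{q/p-1}R_j-w_j\nabla\varphi .
\]
By H\"older's inequality, the first term on the right has \(L^p\) norm at most
\(\|R_j\|_{L^q}\).  Therefore
\begin{equation}\label{eq:monotone}
  \Lambda_p\leq\Bigl(\int|\nabla\varphi|^p\rho_j\Bigr)^{1/p}+o(1)
  \leq\Bigl(\int|\nabla\varphi|^q\rho_j\Bigr)^{1/q}+o(1)=\Lambda_q+o(1).
\end{equation}

\smallskip
\noindent\emph{A potential with gradient of constant length.}
Suppose that \(\Lambda_p=\Lambda_q=a\).  The function
\[
  \Psi(s)=s^q-a^q-\frac qp\,a^{q-p}(s^p-a^p),\qquad s\geq0,
\]
is nonnegative and vanishes only at \(s=a\).  By \eqref{eq:monotone},
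\(\int\Psi(|\nabla\varphi|)\rho_j\to0\).  Lemma~\ref{lem:localization} and
\(C^1_\loc\) compactness give a \(q\)-potential \(\varphi'\) with
\(|\nabla\varphi'|\equiv a\).

If \(a>0\), equation \eqref{eq:qpotential} reduces to \(\Delta\varphi'=a^2\).
Then \(\varphi'\) is smooth, and \eqref{eq:flux} gives \(\Lambda_1\geq a\).
This inequality is trivial if \(a=0\).  By monotonicity, \(\Lambda_r\geq a\)
for every \(r\geq1\).

\smallskip
\noindent\emph{The upper bound.}
By Lemma~\ref{lem:qdefect}, the sequence \(\rho_j\) is also adapted to
\(\varphi'\).  Let \(r>1\), and test the equation of an \(r\)-potential
\(\chi\) with \(\rho_j\).  Using Young's inequality in the last step, we get
\begin{align*}
  \frac1r\Lambda_r^r+\frac{r-1}{r}\int|\nabla\chi|^r\rho_j
  &=-\int|\nabla\chi|^{r-2}\langle\nabla\chi,\nabla\rho_j\rangle\\
  &\leq a\int|\nabla\chi|^{r-1}\rho_j+o(1)\\
  &\leq\frac{a^r}{r}+\frac{r-1}{r}\int|\nabla\chi|^r\rho_j+o(1).
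\end{align*}
Hence \(\Lambda_r\leq a\) for all \(r>1\), and by monotonicity also for
\(r=1\).  So \(\Lambda_r=a\) for every \(r\geq1\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:p}]
By Proposition~\ref{prop:dichotomy}, the function
\(p\mapsto\Lambda_p(\wti M)\) is constant if \(\Lambda_1=\Lambda_2\) and
strictly increasing otherwise.  By Theorem~\ref{thm:main},
\(\Lambda_1=\Lambda_2\) holds exactly when \((M,g)\) is locally symmetric.
\end{proof}

\end{document}
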